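\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb P}
\newcommand{\dd}{\mathbf d}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title[Rational sections and rationality of quadric bundles]{Rational sections and the rationality problem for quadric bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general quadric bundle over $\CP^m$, of any positive relative dimension and of any type with entries $\geq 5$, is not stably rational, retract rational or $\A^1$-connected, unless its restriction to $\CP^{m-2}$ has a rational section. For each such type, the existence of a section therefore decides the rationality problem for all but at most two values of $m$. This holds in every characteristic.
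\end{abstract}

\maketitle

\section{Introduction}

A smooth quadric with a rational point is rational. A quadric bundle $X\to\CP^m$ with a rational section thus has a rational total space. It is natural to ask for a converse: is the existence of a section the only reason for a very general quadric bundle to be rational?

The same question can be asked for weaker notions of rationality. A variety $X$ is stably rational if $X\times\CP^n$ is rational for some $n$, and retract rational if the identity of a dense open subset of $X$ factors through an open subset of an affine space. For smooth projective varieties,
$$
\text{rational}\ \Rightarrow\ \text{stably rational}\ \Rightarrow\ \text{retract rational}\ \Rightarrow\ \text{$\A^1$-connected},
$$
where the last property means that, over every finitely generated separable extension of the ground field, rational points exist and any two are joined by a chain of rational curves \cite{AM}.

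\subsection{Quadric bundles}
We work over an algebraically closed field $k$ of arbitrary characteristic. Let $r\geq 1$. A \emph{type} is a tuple $\dd=(d_0,\dots,d_{r+1})$ of positive integers of the same parity. A quadratic form of type $\dd$ on $\CP^m$ is an expression
\begin{equation}\label{eq:q}
q=\sum_{0\leq i\leq j\leq r+1}a_{ij}(x_0,\dots,x_m)\,z_iz_j ,
\end{equation}
where $a_{ij}$ is homogeneous of degree $(d_i+d_j)/2$. It defines a hypersurface in a split $\CP^{r+1}$-bundle over $\CP^m$. If $q$ is very general, that is, if its coefficients are algebraically independent over the prime field, we denote this hypersurface by
$$
X_m(\dd)\longrightarrow\CP^m .
$$
It is a smooth projective variety whose generic fibre over $\CP^m$ is a smooth quadric of dimension $r$. We call it a quadric bundle whether or not the projection is flat. For $\dd=(d,\dots,d)$ it is a very general hypersurface of bidegree $(d,2)$ in $\CP^m\times\CP^{r+1}$.

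The theorem of Tsen and Lang \cite{lang} gives a rational section if $r+2>2^m$. In the other direction, stable irrationality was proved for many complex conic bundles by Hassett--Kresch--Tschinkel \cite{HKT} and Ahmadinezhad--Okada \cite{AO}, and for type $(2,2,2,2)$ over $\CP^2$ by Hassett--Pirutka--Tschinkel \cite{HPT}. Schreieder settled all but two types of quadric surface bundles over $\CP^2_{\mathbb C}$ in \cite{Sch-ANT}. In \cite{Sch-Duke} he proved stable irrationality over $\mathbb C$ when $2^{m-1}-1\leq r\leq 2^m-2$ and all $d_i\geq 2^m+m-1$. Quadric bundles of much smaller degree underlie the results on hypersurfaces in \cite{Sch-JAMS,hotchkiss,BBPZ}. These methods were extended to products of projective spaces by Lange--Zhang \cite{LZ} and Liang--Xu \cite{LX}; the latter treat in particular bidegree $(d,2)$ in $\CP^m\times\CP^m$ for all $d\geq3$.

These results give sufficient numerical conditions for stable irrationality. Our main result has no numerical condition relating $m$, $r$ and $\dd$. Its input is the absence of a section.

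\begin{theorem}\label{thm:main}
Let $\dd$ be a type with $d_i\geq5$ for all $i$, and let $m\geq2$. If $X_{m-2}(\dd)\to\CP^{m-2}$ has no rational section, then $X_m(\dd)$ is not stably rational, not retract rational and not $\A^1$-connected.
\end{theorem}

For every type and every characteristic there is an integer $s(\dd)$ such that $X_m(\dd)\to\CP^m$ has a rational section if and only if $m\leq s(\dd)$, see Lemma \ref{lem:very-general}. Theorem \ref{thm:main} answers the question above for all but two values of $m$.

\begin{corollary}\label{cor:threshold}
Let $\dd$ be a type with $d_i\geq5$ for all $i$, and let $m\notin\{s(\dd)+1,s(\dd)+2\}$. Then the following are equivalent:
\begin{enumerate}[(1)]
\item $X_m(\dd)\to\CP^m$ has a rational section;
\item $X_m(\dd)$ is rational;
\item $X_m(\dd)$ is stably rational;
\item $X_m(\dd)$ is retract rational;
\item $X_m(\dd)$ is $\A^1$-connected.
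\end{enumerate}
\end{corollary}

Elementary bounds on $s(\dd)$ now give explicit statements. For instance, we obtain the exponential rate at which the transition to rationality occurs when the degree is proportional to $m$. Put $H(\delta)=-\delta\log_2\delta-(1-\delta)\log_2(1-\delta)$ for $0<\delta\leq\frac12$, and $H(\delta)=1$ for $\delta\geq\frac12$.

\begin{corollary}\label{cor:entropy}
Let $\delta,\epsilon>0$ and let $m$ be sufficiently large. A very general hypersurface of bidegree $(\lfloor\delta m\rfloor,2)$ in $\CP^m\times\CP^n$, with $n\geq2$, is rational if $n\geq2^{(H(\delta)+\epsilon)m}$ and is not retract rational if $n\leq2^{(H(\delta)-\epsilon)m}$.
\end{corollary}

For hypersurfaces in $\CP^m\times\CP^n$, one of the two dimensions lost in Theorem \ref{thm:main} can be traded for two degrees.

\begin{theorem}\label{thm:degree}
Let $d\geq3$ and $n\geq m\geq2$. If a very general hypersurface of bidegree $(d-2,2)$ in $\CP^{m-1}\times\CP^n$ has no rational section over $\CP^{m-1}$, then a very general hypersurface of bidegree $(d,2)$ in $\CP^m\times\CP^n$ is not retract rational and not $\A^1$-connected.
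\end{theorem}

\begin{remark}
We do not decide the two remaining values of $m$ in general, and we do not compute $s(\dd)$ exactly. Our argument also leaves open whether the varieties in Theorem \ref{thm:main} have a decomposition of the diagonal.

Some lower bound on the $d_i$ is needed. For the types $(1,\dots,1)$ and $(2,\dots,2)$, projection to $\CP^{r+1}$ and the Tsen--Lang theorem show that $X_m(\dd)$ is rational for all large $m$, although it has no rational section over $\CP^m$.
\end{remark}

\subsection{Outline of the argument}
The hypothesis of Theorem \ref{thm:main} says that a certain quadratic form is anisotropic. It provides no Pfister form and no cohomology class, so the unramified cohomology of \cite{Sch-Duke,Sch-JAMS} is not available. We use the following obstruction instead. We write $p_g(B)>0$ if the variety $B$ is birational to a smooth projective variety with a nonzero regular form of top degree.

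\begin{theorem}\label{thm:obstruction}
Let $R$ be a discrete valuation ring with fraction field $K$ and residue field $k$, and let $X$ be a smooth projective geometrically integral $K$-variety. Let $\mathcal U$ be a flat separated $R$-scheme of finite type whose generic fibre is an open subset of $X$ and whose special fibre $U$ is integral. Suppose that there is a dominant morphism $U\to B$ to a variety $B$ such that:
\begin{enumerate}[(1)]
\item $\dim B>0$ and $p_g(B)>0$;
\item the generic fibre of $U\to B$ is an affine quadric $\{\varphi=c\}$ with a smooth $k(B)$-rational point, where $c\in k(B)$ and $\varphi$ is an anisotropic quadratic form over $k(B)$ in at least two variables.
\end{enumerate}
Then $X_{\bar K}$ is not retract rational and not $\A^1$-connected.
\end{theorem}

The reason is that a chain of rational curves over $k(U)$ which starts at the generic point of $U$ is trapped. It cannot move in $B$, by (1). It cannot escape to infinity in the fibre, because the quadric $\{\varphi=0\}$ at infinity has no rational point.

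To apply this, we degenerate $X_m(\dd)$ to a hypersurface $\varphi(e_1,\dots,e_\rho)=0$ which is singular along $B=\{e_1=\dots=e_\rho=0\}$. In the main case, $B$ is isomorphic to a hypersurface of degree $m+1$ in $\A^m$ with $p_g(B)>0$. Using $m$ of the fibre coordinates, we cut it out by a chain of $m+1$ quadratic equations. The field $k(B)$ embeds into $k(\CP^{m-2})((\tau))$. We arrange that one of the two residue forms of $\varphi$ is a subform of the given anisotropic form on $\CP^{m-2}$, and that the other one, which comes from the chain, is diagonal with monomial entries.

Several ingredients have precedents. That one may work on an open part of a degeneration and ignore the singularities outside it is an idea of Lange and Schreieder \cite{LS}, developed in \cite{LZ}. Hotchkiss \cite{hotchkiss} was the first to bound the degree independently of the dimension for hypersurfaces. Degenerations that are singular along a nonlinear subvariety, with a quadric bundle appearing after rescaling the normal directions, are due to B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ}; their subvariety is rational and their obstruction is an unramified class. Specialization of $R$-equivalence has been used against rationality by Colliot-Th\'el\`ene, Hotchkiss--Stapleton and Fiammengo--L\"uders, see \cite[\S2.2]{FL}. Anisotropic forms were used to control $R$-equivalence on quartics over non-closed fields by Koll\'ar \cite{kollar}, and fibrations over curves of higher genus enter the motivic volume argument of \cite{retract}.

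\section{Preliminaries}

\subsection{Conventions}
The field $k$ is always algebraically closed. Varieties are integral, separated and of finite type over a field. A quadratic form is anisotropic if it has no nontrivial zero; we do not require its polar form to be nondegenerate. We write $\langle w_1,\dots,w_\rho\rangle$ for $\sum w_iu_i^2$. When we speak of a very general object over $k$, we assume that $k$ is large enough for it to exist.

\subsection{$R$-equivalence}
Let $X$ be a proper scheme over a field $L$. Then $R$-equivalence is the equivalence relation on $X(L)$ generated by $f(0)\sim f(\infty)$ for all $L$-morphisms $f\colon\CP^1_L\to X$. We use the following known fact, see \cite{kollar} and \cite[Lemma 2.8]{FL}.

\begin{lemma}\label{lem:R-specialization}
Let $A$ be a discrete valuation ring with fraction field $E$ and residue field $L$, and let $\mathcal X$ be a proper $A$-scheme. The reduction map $\mathcal X(E)=\mathcal X(A)\to\mathcal X(L)$ sends $R$-equivalent points to $R$-equivalent points.
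\end{lemma}

\begin{definition}
A smooth projective $k$-variety $X$ is \emph{$R$-trivial} if the point $\delta_X\in X(k(X))$ given by its generic point is $R$-equivalent over $k(X)$ to a point of $X(k)$.
\end{definition}

\begin{lemma}\label{lem:R-trivial}
Let $X$ be a smooth projective $k$-variety.
\begin{enumerate}[(1)]
\item If $X$ is retract rational or $\A^1$-connected, then it is $R$-trivial.
\item If $\Omega/k$ is an algebraically closed extension, then $X$ is $R$-trivial if and only if $X_\Omega$ is.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that the identity of a dense open $V\subset X$ factors through an open subset of $\A^n$, and let $x\in V(k)$. The line through the images of $\delta_X$ and $x$ gives a rational map $\CP^1_{k(X)}\dashrightarrow X$ through both points, which extends by properness. For $\A^1$-connected varieties, see \cite[Corollary 2.4.4]{AM}.

(2) One direction is base change. Conversely, a chain of rational curves over $\Omega(X)$ amounts to finitely many morphisms $V\times\CP^1\to X_\Omega$, with $V\subset X_\Omega$ dense open, and identities between their restrictions to $0$ and $\infty$. Spread these out over a finitely generated $k$-subalgebra of $\Omega$ and specialize at a $k$-point over which $V$ has nonempty fibre.
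\end{proof}

\subsection{Anisotropic forms}

\begin{lemma}\label{lem:deform}
Let $B$ be a $k$-variety and let $\varphi,\psi$ be quadratic forms on $k(B)^\rho$, with $\varphi$ anisotropic. Let $\Omega/k$ be an algebraically closed extension and let $\lambda\in\Omega$ be zero or transcendental over $k$. Then $\varphi+\lambda\psi$ is anisotropic over $\Omega(B)$.
\end{lemma}
\begin{proof}
A nontrivial zero of $\varphi$ over $\Omega(B)$ spreads out over a finitely generated $k$-subalgebra of $\Omega$. At a general $k$-point it specializes to a nontrivial zero over $k(B)$. This proves the case $\lambda=0$.

Let $\lambda$ be transcendental. By the first case, applied over the algebraic closure of $k(\lambda)$, it suffices to exclude a zero over $k'(B)$ for $k'/k(\lambda)$ finite. A place of $k'$ above $\lambda=0$ induces a discrete valuation of $k'(B)$ with residue field $k(B)$. Scale a nontrivial zero so that its entries are integral and one of them is a unit. Its reduction is a nontrivial zero of $\varphi$, which is impossible.
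\end{proof}

\begin{lemma}\label{lem:springer}
\begin{enumerate}[(1)]
\item If $\varphi_0$ and $\varphi_1$ are anisotropic over a field $F_0$, then $\varphi_0\perp\tau\varphi_1$ is anisotropic over $F_0((\tau))$.
\item Let $w_1,\dots,w_\rho$ be Laurent monomials in $y_1,\dots,y_n$ whose exponent vectors are pairwise distinct modulo $2$. Then $\langle w_1,\dots,w_\rho\rangle$ is anisotropic over $k(y_1,\dots,y_{n-1})((y_n))$, and hence over $k(y_1,\dots,y_n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The value of $\varphi_i$ at a nonzero vector over $F_0((\tau))$ is nonzero of even valuation, as one sees from its leading term. This gives (1), and (2) follows by induction on $n$.
\end{proof}

We also use two classical theorems, both valid in every characteristic. An anisotropic quadratic form over $k(\CP^n)$ has at most $2^n$ variables (Tsen--Lang \cite{lang}). An anisotropic quadratic form stays anisotropic over every finite extension of odd degree (Springer, see \cite[Corollary 18.5]{EKM}).

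\subsection{Very general quadric bundles}\label{subsec:bundles}
Fix $m$ and a type $\dd$, and let $\kappa\in\{0,1\}$ be the common parity of the $d_i$. Consider the split $\CP^{r+1}$-bundle over $\CP^m$ with homogeneous coordinates $x_j$ of bidegree $(1,0)$ and $z_i$ of bidegree $(-\lfloor d_i/2\rfloor,1)$. The forms \eqref{eq:q} are the sections of the line bundle of bidegree $(\kappa,2)$. As all $d_i$ are positive, this is an ample line bundle on a smooth projective toric variety, so it is very ample. By Bertini's theorem, $X_m(\dd)$ is smooth and irreducible. Its fibre over $(1:0:\dots:0)$ is a smooth quadric, hence so is its generic fibre. It has no rational section if and only if $q$, dehomogenized with respect to one of the $x_j$, is anisotropic over $k(\CP^m)$.

The chart $x_0=z_0=1$ of the ambient bundle is an affine space $\A^N$, with $N=m+r+1$ and coordinates $x_1,\dots,x_m,z_1,\dots,z_{r+1}$.

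\begin{definition}
A polynomial on $\A^N$ is \emph{admissible} if it is obtained from a quadratic form of type $\dd$ by setting $x_0=z_0=1$.
\end{definition}

Admissible polynomials form a vector space with a basis of monomials. If all $d_i\geq5$, then it contains every polynomial of degree at most $5$ in the $x_j$ and at most $2$ in the $z_i$.

\begin{lemma}\label{lem:very-general}
\begin{enumerate}[(1)]
\item Whether $X_m(\dd)$ is $R$-trivial, and whether it has a rational section, depends only on $m$, $\dd$ and the characteristic.
\item If some form of type $\dd$ on $\CP^m_k$ is anisotropic over $k(\CP^m)$, then $X_m(\dd)$ has no rational section.
\item There is an integer $1\leq s(\dd)\leq r$ such that $X_m(\dd)$ has a rational section if and only if $m\leq s(\dd)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every very general member is a base change of the geometric generic member of the universal family over the prime field. So (1) follows from Lemmas \ref{lem:R-trivial} and \ref{lem:deform}.

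For (2), let $q$ be anisotropic and let $q'$ be a form of type $\dd$ whose coefficients are algebraically independent over $k$. If $\lambda$ is a further transcendental, then $q+\lambda q'$ is very general. It is anisotropic by two applications of Lemma \ref{lem:deform}.

For (3), an anisotropic form on $\CP^m$ remains anisotropic when viewed on $\CP^{m+1}$, because the extension of function fields is purely transcendental. By (2), the absence of a section passes from $m$ to $m+1$. There is a section for $m\leq1$ by the Tsen--Lang theorem. There is none for $m=r+1$, because $\sum_ix_0^{d_i-1}x_iz_i^2$ is anisotropic by Lemma \ref{lem:springer}.
\end{proof}

\section{The obstruction}

\subsection{Two lemmas}

\begin{lemma}\label{lem:quadric}
Let $\varphi$ be an anisotropic quadratic form in $\rho\geq2$ variables over a field $F$, and let $c\in F$. If $Y=\{\varphi=c\}\subset\A^\rho_F$ has a smooth $F$-point, then $Y$ is geometrically integral and $F$-rational. In particular, $\varphi$ stays anisotropic over $F(Y)$.
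\end{lemma}
\begin{proof}
If the projective quadric $\bar Y=\{\varphi=cu_0^2\}$ were not geometrically integral, it would contain its tangent hyperplane at the given point. Then $\varphi$ would have a linear factor over $F$, and hence a nontrivial zero. So $\bar Y$ is geometrically integral, and projection from the smooth point is birational onto $\CP^{\rho-1}_F$. Purely transcendental extensions preserve anisotropy.
\end{proof}

The next lemma is a form of the standard fact that a variety with $p_g>0$ is not separably uniruled.

\begin{lemma}\label{lem:rigid}
Let $\bar B$ be a smooth projective $k$-variety with $H^0(\bar B,\omega_{\bar B})\neq0$, and let $L$ be a finitely generated separable extension of $k(\bar B)$. Denote by $\beta\colon\Spec L\to\bar B$ the induced point. Then every $L$-morphism $g\colon\CP^1_L\to\bar B_L$ with $g(0)=\beta$ is constant.
\end{lemma}
\begin{proof}
Let $\mathcal T$ be the pullback of the tangent bundle of $\bar B$ to $\CP^1_L$. A $k$-derivation of $L$ acts on the structure sheaf of $\CP^1_L=\CP^1_k\times_k\Spec L$, and so it defines a global section of $\mathcal T$. The value of this section at $0$ is the restriction of the derivation to $k(\bar B)$. As $L/k(\bar B)$ is separable, these values span the fibre of $\mathcal T$ at $0$. Hence $\mathcal T\cong\bigoplus\mathcal O(a_i)$ with all $a_i\geq0$.

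A nonzero section of $\omega_{\bar B}$ does not vanish at $\beta$, so it pulls back to a nonzero section of $\det\mathcal T^\vee$. Thus all $a_i$ are zero, and the differential $\mathcal O(2)\to\mathcal T$ of $g$ over $L$ vanishes.

In characteristic zero, $g$ is therefore constant. In characteristic $p>0$, we can write $g(\zeta)=g_1(\zeta^p)$ for an $L$-morphism $g_1$, where $\zeta$ is the coordinate on $\CP^1_L$. Since $g_1(0)=\beta$, the argument applies again to $g_1$. So the degree of $g$ with respect to an ample line bundle is divisible by every power of $p$, and $g$ is constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:obstruction}}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
We prove that $X_{\bar K}$ is not $R$-trivial, which suffices by Lemma \ref{lem:R-trivial}. Suppose that it is. We may replace $K$ by a finite extension and $R$ by a discrete valuation ring of that extension dominating $R$; this changes neither $k$ nor $U$. So we can assume that $\delta_X$ is $R$-equivalent over $K(X)$ to a point $x\in X(K)$. Put $L=k(U)$.

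\textbf{Step 1.} We specialize this equivalence.

Glue $\mathcal U$ and $X$ along $\mathcal U_K$. The result is of finite type over $R$. It is separated, because the graph of $\mathcal U_K\hookrightarrow X$ is closed in $\mathcal U\times_RX=\mathcal U_K\times_KX$. By Nagata's theorem \cite[Tag 0F41]{stacks}, it is an open subscheme of a proper $R$-scheme $\mathcal X$. The special fibre $\mathcal X_0$ contains $U$ as an open subscheme.

Since $\mathcal U$ is flat and $U$ is integral, the local ring $A$ of $\mathcal U$ at the generic point of $U$ is a discrete valuation ring, with fraction field $K(X)$ and residue field $L$. We apply Lemma \ref{lem:R-specialization} to $\mathcal X\times_RA$. The point $\delta_X$ reduces to the generic point $\delta_U\in U(L)$, and $x$ reduces to a point $\bar x\in\mathcal X_0(k)$. Hence $\delta_U$ and $\bar x$ are $R$-equivalent in $\mathcal X_0(L)$.

\textbf{Step 2.} Let $\beta\in B(L)$ be the image of $\delta_U$, and let $\Sigma\subset U(L)$ be the set of points that map to $\beta$. We show that $\Sigma$ is a union of $R$-equivalence classes of $\mathcal X_0(L)$.

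Let $Y=\{\varphi=c\}$ be the generic fibre of $U\to B$, with projective closure $\bar Y$. Then $\Sigma=Y_L(L)$. By Lemma \ref{lem:quadric}, $L$ is purely transcendental over $k(B)$ and $\varphi$ is anisotropic over $L$. As $\bar Y\setminus Y=\{\varphi=0\}$, we get
\begin{equation}\label{eq:no-infinity}
\bar Y_L(L)=Y_L(L).
\end{equation}

Let $f\colon\CP^1_L\to\mathcal X_0\times_kL$ be an $L$-morphism with $f(0)\in\Sigma$. We have to show that $f(\infty)\in\Sigma$. Choose a smooth projective model $\bar B$ of $B$ with a nonzero top form. Near $0$, the morphism $f$ takes values in $U_L$, and its composition with $U\to B\dashrightarrow\bar B$ extends to a morphism $\CP^1_L\to\bar B_L$ with value $\beta$ at $0$. This morphism is constant by Lemma \ref{lem:rigid}. So $f$ maps a neighbourhood of $0$ into the subscheme $Y_L\subset U_L$, and we obtain a morphism $g\colon\CP^1_L\to\bar Y_L$ which agrees with $f$ near $0$.

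By \eqref{eq:no-infinity}, the open set $g^{-1}(Y_L)$ contains $\infty$. The morphisms $f$ and $g$ agree on all of this open set, since $\mathcal X_0$ is separated. Thus $f(\infty)=g(\infty)\in\Sigma$, which concludes Step 2.

Since $\delta_U\in\Sigma$, Steps 1 and 2 give $\bar x\in\Sigma$. Then $\bar x$ is a $k$-point of $U$ lying over the generic point of $B$. This contradicts $\dim B>0$.
\end{proof}

\subsection{A criterion for quadric bundles}
We use the notation of Section \ref{subsec:bundles}.

\begin{proposition}\label{prop:criterion}
Let $\rho\geq2$, and let $e_i$ and $c_{ij}$, for $1\leq i\leq j\leq\rho$, be polynomials on $\A^N_k$ with the following properties:
\begin{enumerate}[(a)]
\item the scheme $B=\{e_1=\dots=e_\rho=0\}$ is a smooth variety of dimension $N-\rho>0$ with $p_g(B)>0$;
\item the form $\varphi=\sum c_{ij}u_iu_j$ is anisotropic over $k(B)$;
\item the polynomials $P=\sum c_{ij}e_ie_j$, $c_{11}$ and $e_1e_2$ are admissible.
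\end{enumerate}
Then $X_m(\dd)$ is not $R$-trivial.
\end{proposition}
\begin{proof}
Choose an element $\lambda$ and an admissible polynomial $G$ such that $\lambda$ and the coefficients of $G$, in the full monomial basis, are algebraically independent over $k$. Let $k'$ be an algebraic closure of the field that they generate. By Lemma \ref{lem:deform}, the form $\varphi'=\varphi+\lambda u_1u_2$ is anisotropic over $k'(B)$. Over $R=k'[t]_{(t)}$, consider the admissible polynomial
$$
F=P+\lambda e_1e_2-t^2c_{11}+t^3G .
$$
Its coefficients are algebraically independent over $k(\lambda,t)$. So it defines a very general quadric bundle $X$ of type $\dd$ over $K=k'(t)$.

Let $\mathcal U'\subset\A^N_R\times_R\A^\rho_R$ be given by the $\rho+1$ equations
\begin{equation}\label{eq:model}
e_i=tu_i\quad(1\leq i\leq\rho),\qquad\varphi'(u)-c_{11}+tG=0 .
\end{equation}
Modulo the first $\rho$ equations we have $F=t^2(\varphi'(u)-c_{11}+tG)$. Hence the generic fibre of $\mathcal U'$ is the open subset $\{F=0\}\subset\A^N_K$ of $X$. The special fibre is
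$$
U'=\{\varphi'(u)=c_{11}\}\subset B_{k'}\times\A^\rho .
$$
The generic fibre of $U'\to B_{k'}$ contains the point $u=(1,0,\dots,0)$. This point is smooth, because there $\partial\varphi'/\partial u_2=c_{12}+\lambda\neq0$. (The term $\lambda u_1u_2$ is only needed in characteristic $2$.) By Lemma \ref{lem:quadric}, the generic fibre is geometrically integral.

Therefore the preimage $U\subset U'$ of a suitable dense open subset of $B_{k'}$ is integral of dimension $N-1$. Let $\mathcal U$ be the complement of $U'\setminus U$ in $\mathcal U'$. At each point of $U$, the element $t$ and the equations \eqref{eq:model} generate an ideal of height $\rho+2$ in a regular local ring. They thus form a regular sequence in any order, and so $\mathcal U$ is flat over $R$.

All hypotheses of Theorem \ref{thm:obstruction} hold, and its proof shows that $X_{\bar K}$ is not $R$-trivial. We conclude by Lemma \ref{lem:very-general}(1).
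\end{proof}

\section{The chain construction}\label{sec:chain}

In this section we describe the variety $B$ to which Proposition \ref{prop:criterion} will be applied. Let $b\geq2$ and choose $\gamma\in k$ with $\gamma^{b+1}\neq(-1)^b(b+1)^{b+1}$. Put $\ell=\gamma+x_1+\dots+x_b$ and
$$
B_b=\{x_1\cdots x_b\cdot\ell=1\}\subset\A^b .
$$
This is a member of the mirror of the Dwork family. The following lemma is a standard computation with Newton polytopes, going back to Khovanskii. We include it to cover all characteristics.

\begin{lemma}\label{lem:B}
The scheme $B_b$ is a smooth variety of dimension $b-1$ with $p_g(B_b)>0$.
\end{lemma}
\begin{proof}
The scheme $B_b$ lies in the torus $(\A^1\setminus\{0\})^b$, where it is defined by
$$
h=\gamma+x_1+\dots+x_b-(x_1\cdots x_b)^{-1}.
$$
The Newton polytope $\Delta$ of $h$ is a simplex with the origin in its interior, and any $b$ of its vertices form a basis of $\Z^b$. A Minkowski summand of a simplex is homothetic to it or is a point. As the edges of $\Delta$ are primitive, $h$ is irreducible. At a critical point of $h$, all $x_i$ are equal to some $x$ with $x^{b+1}=-1$, and $h=\gamma+(b+1)x$. This is nonzero by the choice of $\gamma$, so $B_b$ is smooth.

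Let $\bar B$ be the closure of $B_b$ in a smooth projective toric variety whose fan refines the normal fan of $\Delta$. The intersection of $\bar B$ with a boundary orbit is defined by the terms of $h$ on a proper face of $\Delta$. After division by a monomial, and in suitable coordinates on the orbit, these terms read $\pm1\pm y_1\pm\dots\pm y_j$ with $j\geq0$. So the intersection is empty or a smooth divisor in the orbit, and $\bar B$ is smooth.

Since the origin is interior to $\Delta$, the function $h$ has a pole along every boundary divisor. Hence the form
$$
\frac1h\cdot\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_b}{x_b}
$$
has a simple pole along $\bar B$ and no other pole. Its residue is a nonzero section of $\omega_{\bar B}$.
\end{proof}

The functions $x_2,\dots,x_b$ are algebraically independent on $B_b$. We regard them as homogeneous coordinates on $\CP^{b-2}$ and put
$$
F_0=k(x_3/x_2,\dots,x_b/x_2)=k(\CP^{b-2}),\qquad\tau=1/x_2 .
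$$

\begin{lemma}\label{lem:embedding}
The inclusion $k(x_2,\dots,x_b)=F_0(\tau)\subset F_0((\tau))$ extends to an embedding $k(B_b)\hookrightarrow F_0((\tau))$.
\end{lemma}
\begin{proof}
Let $\sigma=\gamma+x_2+\dots+x_b$, which has $\tau$-adic valuation $-1$. The field $k(B_b)$ is generated over $F_0(\tau)$ by $\xi=x_1/\sigma$, whose minimal equation is
$$
\xi^2+\xi=(\sigma^2x_2\cdots x_b)^{-1}.
$$
The right-hand side has valuation $b+1>0$. By Hensel's lemma, the equation has a root in $F_0[[\tau]]$.
\end{proof}

Finally, we lower the degree of the equation of $B_b$ by introducing its partial products as new variables $v_1,\dots,v_b$. With $v_0=1$, set
\begin{equation}\label{eq:chain}
e_j=v_j-x_jv_{j-1}\quad(1\leq j\leq b),\qquad e_{b+1}=1-\ell v_b .
\end{equation}
The first $b$ equations say that $v_j=x_1\cdots x_j$. So the subscheme of $\A^{2b}$ defined by $e_1,\dots,e_{b+1}$ is isomorphic to $B_b$.

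\section{Proof of the main results}

We treat small and large relative dimension separately. In the first case, some of the $v_j$ are coordinates on the base, and no hypothesis on sections is needed.

\begin{proposition}\label{prop:small}
Let $d_i\geq5$ for all $i$. If $r\leq m-1$ and $m+r\geq4$, then $X_m(\dd)$ is not $R$-trivial.
\end{proposition}
\begin{proof}
Let $b=\lfloor(m+r+2)/2\rfloor$, so that $3\leq b\leq m$. The coordinates on $\A^N$ other than $x_1,\dots,x_b$ are
\begin{equation}\label{eq:rest}
z_1,\dots,z_{r+1},x_{b+1},\dots,x_m .
\end{equation}
If $m+r$ is odd, there are $b$ of them. We call them $v_1,\dots,v_b$, in this order, and put $J=\{1,\dots,b+1\}$. If $m+r$ is even, there are $b-1$ of them. We then call them $v_2,\dots,v_b$, set $v_1=x_1$, and put $J=\{2,\dots,b+1\}$. In both cases the polynomials $e_j$ from \eqref{eq:chain}, for $j\in J$, define a subscheme $B\cong B_b$ of codimension $|J|$ in $\A^N$. By Lemma \ref{lem:B}, condition (a) of Proposition \ref{prop:criterion} holds.

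Define
$$
w_1=x_2x_3,\qquad w_2=1,\qquad w_{j+1}=x_j\quad(2\leq j\leq b),\qquad P=\sum_{j\in J}w_je_j^2 .
$$
The $w_j$ are distinct squarefree monomials in $x_2,\dots,x_b$. Their exponent vectors stay distinct modulo $2$ when written in the basis $x_3/x_2,\dots,x_b/x_2,\tau$ of the group of Laurent monomials. By Lemmas \ref{lem:springer} and \ref{lem:embedding}, the diagonal form with entries $w_j$ is anisotropic over $k(B)$. This is condition (b).

Each $e_j$ has total degree at most $2$, and degree at most $1$ in the $z_i$. For $j\geq2$, the polynomial $w_je_j^2$ therefore has degree at most $5$ in $x_1,\dots,x_m$. If $1\in J$, then $e_1=z_1-x_1$, and $w_1e_1^2$ has degree $4$ in these variables. So $P$ is admissible, and so are $w_2$ and $e_2e_3$. Listing $e_2$ and $e_3$ first, we obtain condition (c). The result follows from Proposition \ref{prop:criterion}.
\end{proof}

\begin{proposition}\label{prop:large}
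Let $d_i\geq5$ for all $i$. If $r\geq m\geq2$ and $X_{m-2}(\dd)$ has no rational section, then $X_m(\dd)$ is not $R$-trivial.
\end{proposition}
\begin{proof}
By assumption, there is a form
$$
\bar q=\sum_{0\leq i\leq j\leq r+1}a_{ij}(x_2,\dots,x_m)\,z_iz_j
$$
of type $\dd$ on $\CP^{m-2}$ which is anisotropic over $F_0=k(\CP^{m-2})$. The Tsen--Lang theorem gives $m+2\leq r+2\leq2^{m-2}$, so $m\geq5$. Recall that $\kappa\in\{0,1\}$ is the parity of the $d_i$.

\textbf{Step 1.} We write down the polynomial $P$.

Choose distinct squarefree monomials $w_1,\dots,w_{m+1}$ in $x_2,\dots,x_m$ with
$$
\deg w_j\leq3\qquad\text{and}\qquad\deg w_j\not\equiv\kappa\pmod2 .
$$
This is possible, because for $m\geq5$ both $1+\binom{m-1}2$ and $(m-1)+\binom{m-1}3$ are at least $m+1$. Take $b=m$ and $v_j=z_j$ in \eqref{eq:chain}, and put
$$
P=\sum_{j=1}^{m+1}w_je_j^2+\sum_{m<i\leq j\leq r+1}a_{ij}(x_2,\dots,x_m)\,z_iz_j .
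$$
We view $P$ as a quadratic form $\varphi$ evaluated at the $r+2$ polynomials
$$
e_1,\dots,e_{m+1},z_{m+1},\dots,z_{r+1}.
$$
These define a subscheme $B\cong B_m$ of $\A^N$, of dimension $m-1=N-(r+2)$. So condition (a) of Proposition \ref{prop:criterion} holds by Lemma \ref{lem:B}.

Each $e_j$ has degree at most $1$ in the $x_i$ and at most $1$ in the $z_i$. Hence $w_je_j^2$, $w_1$ and $e_1e_2$ are admissible. The second sum in $P$ is admissible because $\bar q$ has type $\dd$. This gives condition (c).

\textbf{Step 2.} We show that $\varphi$ is anisotropic over $k(B)$.

By Lemma \ref{lem:embedding}, we may work over $F_0((\tau))$, where $\tau=1/x_2$. Write
$$
a_{ij}=x_2^{(d_i+d_j)/2}\,\bar a_{ij},\qquad w_j=x_2^{\deg w_j}\,\bar w_j
$$
with $\bar a_{ij},\bar w_j\in F_0$. Rescaling the variables of $\varphi$ by powers of $x_2$, we find
$$
\tau^\kappa\varphi\cong\varphi_0\perp\tau\varphi_1,\qquad
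\varphi_0=\sum_{m<i\leq j\leq r+1}\bar a_{ij}z_iz_j,\qquad
\varphi_1=\langle\bar w_1,\dots,\bar w_{m+1}\rangle .
$$
The form $\varphi_0$ is the restriction of $\bar q$ to a subspace, so it is anisotropic over $F_0$.

A squarefree monomial in $x_2,\dots,x_m$ is determined by the parity of its degree and by its exponents in $x_3,\dots,x_m$. Hence the $\bar w_j$ are distinct squarefree monomials in $x_3/x_2,\dots,x_m/x_2$, and $\varphi_1$ is anisotropic over $F_0$ by Lemma \ref{lem:springer}(2). By Lemma \ref{lem:springer}(1), $\varphi$ is anisotropic. This is condition (b), and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $s(\dd)\geq1$, the hypothesis forces $m\geq4$. Thus $X_m(\dd)$ is not $R$-trivial, by Proposition \ref{prop:small} if $r\leq m-1$ and by Proposition \ref{prop:large} if $r\geq m$. By Lemma \ref{lem:R-trivial}, it is neither $\A^1$-connected nor retract rational. In particular, it is not stably rational.
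\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
If $m\leq s(\dd)$, the generic fibre is a smooth quadric with a rational point, and all five statements hold. If $m\geq s(\dd)+3$, then neither $X_m(\dd)$ nor $X_{m-2}(\dd)$ has a rational section. By Theorem \ref{thm:main}, all five statements fail.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Here $r+1=n$ and $\dd=(d,\dots,d)$. Take $b=m$ and $v_j=z_j$ in \eqref{eq:chain}, and put $e_{j+1}=z_j$ for $m<j\leq n$. The polynomials $e_1,\dots,e_{n+1}$ define $B\cong B_m$, and condition (a) of Proposition \ref{prop:criterion} holds.

The closure of $B_m$ in $\CP^m$ is an integral hypersurface of degree $m+1$. Project it to $\CP^{m-1}$ from a point outside it if $m$ is even, and from one of its smooth points if $m$ is odd. The projection is given by polynomials $\pi_0,\dots,\pi_{m-1}$ of degree at most $1$ in $x_1,\dots,x_m$. The extension $k(B)/k(\CP^{m-1})$ has degree $m+1$ or $m$, respectively, which is odd in both cases.

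By assumption, there is a form $\sum a_{ij}u_iu_j$ in $u_1,\dots,u_{n+1}$, with $a_{ij}$ homogeneous of degree $d-2$, which is anisotropic over $k(\CP^{m-1})$. Put $c_{ij}=a_{ij}(\pi_0,\dots,\pi_{m-1})$. Condition (b) holds by Springer's theorem on extensions of odd degree. Condition (c) holds because $\deg c_{ij}\leq d-2$, while each $e_j$ has degree at most $1$ in the $x_i$ and at most $1$ in the $z_i$. We conclude by Proposition \ref{prop:criterion} and Lemma \ref{lem:R-trivial}.
\end{proof}

For Corollary \ref{cor:entropy} we need bounds on the existence of sections. The first one is the counting argument of Tsen and Lang, averaged over the degree of the section.

\begin{lemma}\label{lem:bounds}
Let $\dd$ be any type.
\begin{enumerate}[(1)]
\item If $\sum_i\theta^{d_i}>(1+\theta)^{m+1}$ for some real number $0<\theta<1$, then $X_m(\dd)$ has a rational section.
\item If there are distinct subsets $I_0,\dots,I_{r+1}\subset\{1,\dots,m\}$ with $|I_i|\leq d_i$, then $X_m(\dd)$ has no rational section.
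\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $h(j)$ be the dimension of the space of forms of degree $j$ in $x_0,\dots,x_m$, with $h(j)=0$ unless $j$ is a non-negative integer. Substitute for each $z_i$ in \eqref{eq:q} an unknown form of degree $(D-d_i)/2$. Then $q=0$ becomes a system of $h(D)$ homogeneous equations in $\sum_ih((D-d_i)/2)$ unknowns. If there is no rational section, this system has only the trivial solution, and so $\sum_ih((D-d_i)/2)\leq h(D)$ for all $D\geq0$. Multiplying by $\theta^D$ and summing over $D$, we get
$$
\frac{\sum_i\theta^{d_i}}{(1-\theta^2)^{m+1}}\leq\frac1{(1-\theta)^{m+1}},
$$
which contradicts the assumption.

(2) The diagonal form with entries $x_0^{d_i-|I_i|}\prod_{j\in I_i}x_j$ has type $\dd$ and is anisotropic by Lemma \ref{lem:springer}. Now apply Lemma \ref{lem:very-general}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entropy}]
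Let $d=\lfloor\delta m\rfloor$, which is at least $5$ for large $m$, and let $r=n-1$. We have
$$
\inf_{0<\theta<1}\log_2\bigl((1+\theta)\theta^{-\delta}\bigr)=H(\delta).
$$
The infimum is attained at $\theta=\delta/(1-\delta)$ if $\delta<\frac12$, and is approached as $\theta\to1$ otherwise. So we can fix $\theta$ such that $(1+\theta)^{m+1}\theta^{-d}\leq2^{(H(\delta)+\epsilon)m}$ for all large $m$. If $n\geq2^{(H(\delta)+\epsilon)m}$, then Lemma \ref{lem:bounds}(1) gives a rational section, and the hypersurface is rational.

By Stirling's formula, $\sum_{i\leq d}\binom{m-2}i=2^{(H(\delta)+o(1))m}$. If $n\leq2^{(H(\delta)-\epsilon)m}$ and $m$ is large, then $\{1,\dots,m-2\}$ has $n+1$ distinct subsets with at most $d$ elements. By Lemma \ref{lem:bounds}(2), $X_{m-2}(d,\dots,d)$ has no rational section, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
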